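\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\h}{\mathbb H}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathbb W}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\pf}{\paragraph{Proof.}}
\newcommand{\done}{\quad$\blacksquare$\medskip}
\allowdisplaybreaks

\begin{document}
\title{Nonexistence of Inertial Manifolds for the\\
Damped Navier--Stokes Equations on a Curved Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
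\maketitle

\begin{abstract}
We prove that the two-dimensional Navier--Stokes equations with linear
friction and a time-independent force need not have an inertial manifold.
For any positive viscosity and friction, we construct a smooth metric and a
smooth steady force on the torus such that the global attractor lies in no
finite-dimensional Lipschitz submanifold of the phase space, invariant or
not. The flow on this attractor is not bi-Lipschitz conjugate to that of any
Lipschitz ordinary differential equation. The equations are not truncated,
and no normal hyperbolicity is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}
Our subject is the damped and driven Navier--Stokes system
\begin{equation}\label{NS}
\partial_tu+\nabla_uu+\alpha u+\nabla\pi=\nu\Delta u+{\bf f},\qquad
\operatorname{div}u=0,
\end{equation}
on a closed Riemannian surface. Here $\Delta$ is the Hodge Laplacian,
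$\nu,\alpha>0$ are constants, and ${\bf f}$ does not depend on time. The
friction term damps the harmonic fields, on which viscosity does not act. The
system generates a semi-group $S(t)$ on the space $\h$ of square integrable
divergence-free fields, with a compact finite-dimensional global attractor
$\A$ (see \cite{Ily}, \cite{IMT}).

Jones \& Shkoller \cite{JS} showed that a normally hyperbolic inertial
manifold survives $C^1$ perturbations of the semi-group, numerical schemes
among them. For the Navier--Stokes equations they treated only unstable
manifolds. Whether these equations have an inertial manifold at all has been
asked since Foias, Sell, \& Temam introduced the notion in \cite{FST}. We
show that for (\ref{NS}) the answer is in general no.

By a \emph{Lipschitz submanifold} we mean a subset of $\h$ which is locally a
Lipschitz graph over a finite-dimensional subspace. Every finite-dimensional
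$C^1$ submanifold is one. An inertial manifold is a positively invariant,
exponentially attracting Lipschitz submanifold containing $\A$. A
\emph{Lipschitz inertial form} is a bi-Lipschitz embedding of $\A$ in some
$\R^d$ taking solutions to solutions of a Lipschitz ODE.

\begin{thm}\label{main}
Let $\nu,\alpha>0$. There are a $C^\infty$ metric and a $C^\infty$
time-independent force on the two-torus for which
\begin{equation}\label{goal}
\inf\left\{\frac{\|S(1)u_1-S(1)u_2\|}{\|u_1-u_2\|}:\
u_1,u_2\in\A,\ u_1\ne u_2\right\}=0 .
\end{equation}
For these data no Lipschitz submanifold contains $\A$. There is no inertial
manifold, and there is no Lipschitz inertial form.
\end{thm}

The metric and the force are invariant under a circle of rotations, and
(\ref{goal}) is locally generic in an infinite-dimensional space of such
data. Our proof needs both a nonflat metric and $\alpha>0$. It does not
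settle the problem for the flat torus, for plane domains, or without
friction.

Recently, Ingimarson, Kukavica, \& Xu \cite{IKX} constructed inertial
manifolds on the round sphere for every viscosity and every steady force,
with Hodge viscosity and $\alpha=0$. Their proof uses the large gaps in the
spectrum of the sphere. On the flat torus there are positive results with
hyperviscosity (see \cite{Guo}). On the negative side, the spectra at several
equilibria were used as obstructions by Mallet-Paret, Sell, \& Shao
\cite{MSS} and by Romanov \cite{Ro2}. Eden, Kalantarov, \& Zelik \cite{EKZ}
obtained (\ref{goal}) for abstract parabolic equations, and Kostianko \&
Zelik \cite{KZ} for reaction-diffusion-advection systems. In those two works
the nonlinearity is designed for the purpose. Superexponential decay of a
passive scalar was obtained in \cite{Row} by designing a time-dependent
drift. We know of no earlier counterexample for an autonomous Navier--Stokes
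equation. The step from (\ref{goal}) to the other assertions of
Theorem \ref{main} is due to Romanov \cite{Ro1}.

The mechanism is as follows. Along a rotation-invariant solution, the
linearized equation splits into Fourier sectors. We arrange that the
rotation-invariant dynamics is chaotic, and that for every large $n$ the
$n$th and $(n+1)$st Floquet exponents, coming from different sectors, cross
as the periodic orbit varies. An instability breaks the symmetry from time to
time and couples the sectors. At each crossing, an arbitrarily small change
of the data then pushes a tangent vector of the attractor one place further
down the spectrum. Thus the attractor acquires tangent vectors with
arbitrarily large decay rates.

That a lack of domination lets one turn tangent directions by small
perturbations is an idea of Ma\~n\'e \cite{Ma}. Our gluing is a form of Lin's
method \cite{Lin}. The bracket argument of Section 3 adapts arguments for
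degenerate noise, in particular \cite{KNS}, with a space variable in the role
of time. We use the standard theories of exponential dichotomies \cite{He},
of shadowing for semiflows \cite{HL}, of center manifolds \cite{VG}, and of
semiclassical operators \cite{Zw}. One cited result, a theorem of Wilczak
\cite{Wi} stated in the appendix, has a computer-assisted proof.

Section 2 states three conditions which imply (\ref{goal}) for generic data.
Section 3 shows that rotation-invariant perturbations are rich enough for our
purposes, and Section 4 proves that the conditions suffice. In Section 5 we
construct a torus which satisfies them, and in Section 6 we deduce
Theorem \ref{main}.

\section{The PDE}
\subsection{Preliminaries}
Rescaling the time, the velocity and the metric, we take $\nu=\alpha=1$. Let
$x\in\R/2\pi\Z$, let $y$ run over a circle, and let the metric be
$\rho(y)(dx^2+dy^2)$. We write the velocity and the force as one-forms
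$U\,dx+V\,dy$ and $f(y)\,dx+F\,dy$, with $F$ a constant. Put
$D=\partial_t+1$. In terms of the vorticity $\omega$ and the Bernoulli
pressure $P$, equation (\ref{NS}) is
\begin{equation}\label{side}
\begin{aligned}
V_y&=-U_x, & \omega_y&=V\omega-P_x-DU+f,\\
U_y&=V_x-\rho\omega,\qquad & P_y&=\omega_x-U\omega-DV+F .
\end{aligned}
\end{equation}
Our parameter is $p=(\rho,f)\in C^2$. The space $\h$ and its norm do not
depend on $p$, and $S(t)u$ is smooth in $(u,p)$ for $t>0$. We write the
equation as $\dot u=\mathcal F(u)$ and its linearization as $\dot w=L(u)w$.

The coefficients do not depend on $(t,x)$. Hence a bounded entire solution,
and the entire solutions of the linearized and adjoint equations along it,
are analytic in $(t,x)$, with local Cauchy estimates which are uniform in $t$
and $y$ (see \cite{An} for the method). This gives backward uniqueness. Since
the right side of (\ref{side}) has order one in $(t,x)$, the uniqueness part
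of Ovsyannikov's theorem \cite{Tr} also gives the following.
\begin{itemize}
\item[(U)] An entire solution of the linearized or adjoint equation with zero
mean in $x$ vanishes if its $dy$ component vanishes for $y$ in an interval.
\end{itemize}

Let $\pi_k$ be the projection onto the \emph{sector} $\h_k$ of fields
proportional to $e^{ikx}$. The \emph{flux} $c(t)=\pi_0V$ does not depend on
$y$. We call the elements of $\h_0$ \emph{symmetric}. In the coordinate $s$
given by $ds=\rho\,dy$, symmetric solutions have vorticity $\Omega=-U_s$ and
satisfy
\begin{equation}\label{sym}
DU+cU_s=\rho U_{ss}+f,\qquad Dc=F+\int UU_s\,\varpi\,ds,\qquad
\varpi=\frac{\rho^{-1}}{\int\rho^{-1}ds}.
\end{equation}
By the maximum principle, a bounded entire symmetric solution is determined
by its flux. Along such a solution the linearized equation preserves each
sector. For $k\ne0$ it reads, with primes denoting $\partial_y$,
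\begin{equation}\label{sector}
\rho D\omega=\omega''-k^2\omega-c\omega'-ikU\omega-v\Omega',\qquad
v=ik(\partial_y^2-k^2)^{-1}(\rho\omega).
\end{equation}
Put $Q(\varphi)=\int(|\varphi'|^2+k^2|\varphi|^2)\,dy$. An integration by
parts gives
\begin{equation}\label{nonloc}
\Big|\int v\Omega'\bar\varphi\,dy\Big|\le
2|k|^{-1}\|\Omega\|_\infty\|\rho\omega\|_{L^2}\,Q(\varphi)^{1/2}.
\end{equation}

The real space $\B$ of fields with frequencies $k\in3\Z$ is invariant. Along
solutions in $\B$, the linearized equation preserves the complex space
$\W=\bigoplus_{k\in1+3\Z}\h_k$. Our orbits will lie in $\B$ and our tangent
vectors in $\W$.

A \emph{mode} is a pair $a=(k,j)$ with $j\ge1$ and $k\in1+3\Z$ or
$k\in3\N=\{3,6,\dots\}$. This list of $k$ contains one of each pair of
conjugate sectors. Let $R$ be a symmetric periodic orbit of period $T$;
periods always mean minimal periods. We denote by $\Lambda_a(R)$ the $j$th
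Floquet multiplier in $\h_k$, in order of decreasing modulus and with
multiplicity. The \emph{exponent} is $\chi_a(R)=T^{-1}\log|\Lambda_a(R)|$, or
$-\infty$ if there are fewer than $j$ multipliers. By (\ref{nonloc}), only
finitely many exponents exceed any given number, locally uniformly in $p$.
The mode $(3,1)$ is denoted by $\star$. A finite set of modes of $\W$ is
\emph{leading} if no mode of $\W$ outside the set has a larger exponent than
a mode inside it.

\subsection{Sufficient conditions for nonexistence}
\begin{cond}[Recurrence]\label{cA}
There are symmetric periodic orbits $\Gamma_0,\dots,\Gamma_3$ with distinct
periods which are hyperbolic in $\h_0$. Any two are joined in both directions
by orbits which are transversal in $\h_0$.
\end{cond}
A periodic orbit which is hyperbolic in $\h_0$ and joined in this way to
$\Gamma_0$ is called \emph{admissible}. By shadowing, any two admissible
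orbits are joined in this way.

\begin{cond}[Symmetry breaking]\label{cB}
We have $\chi_\star(\Gamma_i)>0$ for $i=0,3$, and
$-\infty<\chi_\star(\Gamma_i)<0$ for $i=1,2$. All other modes with $k\in3\N$
have negative exponents at all four orbits.
\end{cond}
For positive weights $\theta=(\theta_1,\theta_2,\theta_3)$ with sum one, put
$\chi_a(\theta)=\sum\theta_i\chi_a(\Gamma_i)$. Let $\Sigma$ be the open
segment on which $\chi_\star(\theta)=0$.

\begin{cond}[Crossing]\label{cC}
At least $M\ge2$ modes of $\W$ have positive exponents at $\Gamma_0$. There
are $\theta,\theta'\in\Sigma$ such that no set of $M$ or more modes is
leading for both $\theta$ and $\theta'$.
\end{cond}
In particular, infinitely many of the $\chi_a(\theta)$ are finite.

\begin{thm}\label{abs}
Let $p_0$ be smooth and let $J$ be an open interval. Let $\mathcal U$ be a
$C^2$-open neighborhood of $p_0$ among the parameters which equal $p_0$
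outside $J$. Suppose that Conditions \ref{cA}--\ref{cC} hold on $\mathcal U$,
with a fixed $M$ and with the $\Gamma_i$ depending continuously on $p$. Then
(\ref{goal}) holds on a $C^\infty$-residual set of smooth $p\in\mathcal U$.
\end{thm}

We shall use two kinds of \emph{connection} from an admissible orbit $R$ to
another, $R'$, of different period. The first is a symmetric transversal one.
For the second, suppose that $\chi_\star(R)>0$ and that all other exponents
of $R$ and $R'$ with $k\in3\N$ are negative. A symmetric transversal
connection is then transversal in $\B$ as well. It lies in a family of
connections parametrized, up to time shift, by the complex coefficient of the
Floquet solution $\star$ at $t=-\infty$. Those with a small nonzero
coefficient are called \emph{asymmetric}. By (U), their components
$\pi_3V$ do not vanish identically on any interval of $y$.

Let $I$ and $I'$ be leading sets at $R$ and $R'$. If there are strict gaps,
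exponential dichotomies on the two half-lines define two spaces of solutions
in $\W$ along the connection. The space $E_I$ has dimension $|I|$ and is
asymptotic at $-\infty$ to the modes in $I$. The space $F_{I'}$ has
codimension $|I'|$ and is asymptotic at $+\infty$ to the modes outside $I'$.

We also allow one mode of the set to have the same exponent as one outside
it, provided their sectors differ. If $\h_k$ is the sector of the former, we
replace $w$ on the half-line by $e^{\epsilon t\pi_k}w$, with $\epsilon>0$
small. This opens a gap. The coupling between sectors still decays
exponentially, so $E_I$ and $F_{I'}$ are again defined. They depend smoothly
on $p$ and on the connection. For a symmetric connection we also use these
spaces within a single sector.

\section{Perturbation of the PDE}
Fix $r\ge4$. We call $p\in\mathcal U$ \emph{rough} if $p\in W^{r,\infty}$ and
the functions $\rho^{(r)}$, $f^{(r)}$ have one-sided limits everywhere, with
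disjoint sets of jumps which are both dense in some interval $J'\subset J$.
Rough parameters approximate smooth ones in $C^{r-1}$. Until the end of the
proof of Proposition \ref{deep}, a perturbation means the addition of a small
$C^r$ pair supported in $\bar J$. This preserves roughness.

\subsection{Variational formulae}
Let $\la\cdot,\cdot\ra$ be the bilinear $L^2$ pairing. Suppose that the $w_l$
solve the linearized equation along $u$, that the $\psi_l$ solve its adjoint,
and that
\begin{equation}\label{adj}
-\dot\psi^0=L^*\psi^0+\sigma,\qquad
\la\sigma,\xi\ra=\re\sum_l\la\psi_l,L'[\xi]w_l\ra ,
\end{equation}
where $L'$ is the derivative of $L$ in $u$. This says that $(\psi^0,\psi_l)$
solves the adjoint of the linearization of the system
$\dot u=\mathcal F(u)$, $\dot w_l=L(u)w_l$. We consider the linear form
\begin{equation}\label{form}
\delta p\mapsto\int\Big(\la\psi^0,\partial_p\mathcal F\,\delta p\ra
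+\re\sum_l\la\psi_l,(\partial_pL\,\delta p)w_l\ra\Big)dt
\end{equation}
in two situations. In both there is at least one pair $(w_l,\psi_l)$, and all
$w_l$, $\psi_l$ are nonzero.

\medskip\noindent{\bf Periodic forms.}
Here $u$ is admissible and the integral is over one period. The $w_l$ are
Floquet solutions in sectors from our list, and no two have both the same
sector and the same multiplier. The $\psi_l$ are adjoint Floquet solutions
for the same sectors and multipliers, and $\psi^0$ is symmetric and periodic.

Such a form represents $\re\sum\Lambda_l^{-1}\la\psi_l,\delta\mathcal M\,
w_l\ra$, where $\mathcal M$ is the monodromy operator. To see this, rescale
time to keep the period fixed. The variations $\xi$ of the orbit and $\tau$
of $\log T$ solve
$\dot\xi-L\xi-\tau\dot u=\partial_p\mathcal F\,\delta p$. By hyperbolicity,
the operator on the left is onto, with kernel spanned by $(\dot u,0)$. The
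contribution of $(\xi,\tau)$ to the variation is
$\re\sum\oint\la\psi_l,(L'[\xi]+\tau L)w_l\ra\,dt$. It vanishes on the
kernel, where the integrand is the derivative of $\la\psi_l,Lw_l\ra$. So it
factors through the operator, and this produces $\psi^0$. Adding a multiple
of $\delta T$ only adds a homogeneous periodic solution to $\psi^0$.

\medskip\noindent{\bf Connection forms.}
Here $u$ is a connection and the integral is over $\R$. Let $|I|=|I'|$, and
suppose that $E_I\cap F_{I'}$ has constant positive dimension for all nearby
$p$ in a manifold $\V$ and all nearby connections of the same kind. Take
$w\ne0$ in the intersection and $\psi\ne0$ annihilating $E_I+F_{I'}$. For
small $\epsilon$ the dichotomies give
\[
\|w\|\,\|\psi\|\le Ce^{\epsilon|t|},\quad
\sum_k\|\pi_kw\|\,\|\pi_{-k}\psi\|\le Ce^{-\epsilon|t|/2},\quad
\|u-\pi_0u\|\le Ce^{-5\epsilon|t|}.
\]
Extend $w$ smoothly within the intersection. The variations of $u$ and $w$
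obey the same bounds up to powers of $|t|$. Thus $\la\psi,\delta w\ra$ tends
to zero at both ends, and
\begin{equation}\label{mel}
\re\int\la\psi,(\partial_pL\,\delta p+L'[\delta u])w\ra\,dt=0 .
\end{equation}
Let $\partial_t-L$ act on functions $\xi$ with values in $\B$, or in $\h_0$
if $u$ is symmetric. Use the parabolic $L^2$ spaces with weight
$e^{-\epsilon|t|/4}$ on $\pi_0\xi$ and $e^{2\epsilon|t|}$ on $\xi-\pi_0\xi$.
By transversality this operator is onto, and its kernel is tangent to the
family of connections. The functional $\int\la\sigma,\xi\ra\,dt$ is bounded,
and it vanishes on the kernel by (\ref{mel}) with $\delta p=0$. Hence
(\ref{adj}) has a solution with $\pi_0\psi^0=O(e^{-\epsilon|t|/4})$ and
$\psi^0=O(e^{2\epsilon|t|})$. By (\ref{mel}), the resulting form
(\ref{form}) vanishes on the tangent space of $\V$.

\subsection{Independence and general position}
\begin{prop}\label{rich}
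Let $p$ be rough. Take periodic forms on finitely many orbits with distinct
periods, and at most one connection form, with at least one form in all. Then
their sum does not vanish identically.
\end{prop}
\pf
Suppose that it does. Write (\ref{side}) as
${\bf z}_y=X_0-\rho X_1+fX_2$, where ${\bf z}=(V,U,\omega,P)$,
$X_1=(0,\omega,0,0)$ and $X_2=(0,0,1,0)$. We regard the $X_i$ as vector
fields on functions of $(t,x)$, with bracket $[X,Z]=Z'X-X'Z$, where primes
now denote linearization.

The adjoint solutions correspond to solutions $\Psi^0,\Psi_l$ of the formal
adjoint of the same linearized system, written as in (\ref{side}). The last
component of each $\Psi$ is the $dy$ component of the adjoint velocity. Let
${\bf z}_l$ represent $w_l$. For $Z$ in the Lie algebra generated by the
$X_i$, put
\[
\ell_Z(y)=\sum_{\rm orbits}\iint\Big(\Psi^0\cdot Z({\bf z})
+\re\sum_l\Psi_l\cdot Z'({\bf z}){\bf z}_l\Big)dx\,dt .
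\]
On a connection, each term either pairs opposite sectors or contains a factor
$u-\pi_0u$. So the integrand decays exponentially after integration in $x$.
We may therefore integrate by parts, and
\[
\partial_y\ell_Z=\ell_{[X_0,Z]}-\rho\,\ell_{[X_1,Z]}+f\,\ell_{[X_2,Z]} .
\]
By induction, every $\ell_Z$ is of class $C^r$. Suppose $\ell_Z=0$ on $J'$.
Differentiate the identity $r$ times and take jumps. We find
$\ell_{[X_1,Z]}=0$ and $\ell_{[X_2,Z]}=0$ on dense sets, hence on $J'$, and
then $\ell_{[X_0,Z]}=0$ there. Our assumption says that
$\ell_{X_1}=\ell_{X_2}=0$ on $J'$. So $\ell_Z=0$ on $J'$ for every $Z$ in the
ideal $\mathfrak g$ generated by $X_1$ and $X_2$.

Write $\partial=\partial_x$, $Z_A=(0,0,0,A\omega)$ for an operator $A$, and
$T_G=(0,0,0,G)$ for a differential polynomial $G$ in $V$. If $A$ has constant
coefficients, put
\[
W_A=[Z_A,X_0]=\big(0,\,0,\,-\partial A\omega,\,-A(V\omega-P_x-DU)\big).
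\]
Direct computation gives
\begin{gather*}
[[X_2,X_1],X_0]=-X_2-Z_1,\qquad [[X_2,X_0],Z_1]=T_V,\qquad
[Z_1,W_1]=2Z_\partial,\\
[[X_1,W_1],W_1]-[X_1,W_\partial]=2Z_{D\partial},\qquad
[W_\partial,W_{D\partial}]=Z_{\partial V_t\partial^2},
\end{gather*}
where $V_t$ acts by multiplication. Moreover
$[[T_G,X_0],Z_A]=-T_{A\partial G}$ if the coefficients of $A$ depend only on
$V$. Hence $T_G\in\mathfrak g$ for every
\[
G=\partial^{n_q}O_q\cdots\partial^{n_1}O_1\partial^{n_0}V,\qquad
O_i\in\{D\partial^2,\ \partial V_t\partial^3\}.
\]
By analyticity in $x$, the identity $\ell_{T_G}=0$ persists when each
$\partial^{n_i}$ is replaced by a translation in $x$. Taking Fourier
coefficients, we may replace it by a projection $\pi_{k_i}$.

If an asymmetric connection is present, take all $k_i\in1+3\Z$. Otherwise
take them all equal to one $k$ from our list. In either case $\pi_{k_0}V=0$
on every orbit. So the terms with $\Psi^0$ drop out, and only the last factor
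$V$ in $G$ is linearized. Each $\partial$ now acts as a nonzero constant. The
operators at our disposal are thus $\partial_t$, multiplication by $\dot c$,
and multiplication by $\pi_{\pm3}V_t$. By commutation, they include
multiplication by any polynomial in $\dot c,\ddot c,\dots$.

The bounded map $t\mapsto(\dot c,\ddot c,\dots)$ is injective on the disjoint
union of the orbits. Indeed, $\dot c$ is analytic, it has different periods
on the different periodic orbits, and it is not periodic on the connection.
By the Stone--Weierstrass theorem, the integrands in $t$ therefore vanish on
each orbit separately.

Let $v$ and $\tilde v$ be the $dy$ components of $w$ and $\psi$. On an
asymmetric connection we obtain
\[
(\pi_{-k\mp3n}\tilde v)\,(\pi_{\pm3}V_t)^n\,(\pi_kv)=0\qquad
(k\in1+3\Z,\ n\ge0,\ y\in J').
\]
The factors are analytic in $t$. By (U), there is $y\in J'$ at which none of
$v$, $\tilde v$, $\pi_3V_t$ vanishes identically, and this is a
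contradiction. On a symmetric connection the same argument applies with
$n=0$. If there is no connection, then on each periodic orbit
$\sum_l\tilde v_l\,\partial_t^nv_l=0$ for all $n$, the sum being over one
sector. Hence $\sum_l\tilde v_l(t)v_l(t')=0$ for all $t,t'$. The multipliers
in this sum are distinct, so each term vanishes, again contradicting (U).
\done

\begin{lemma}\label{gen}
Let $p$ be rough, and let all periodic orbits below be admissible, with
distinct periods.
\begin{itemize}
\item[(a)] The logarithms of finitely many simple multipliers $\Lambda_a$
define a submersion at $p$. The same holds if some of them are divided by the
period.
\end{itemize}
Let $\V$ be a manifold near $p$ defined by finitely many independent
equations $\chi_a(R)=\chi_b(R)$ for simple multipliers. Then each of the
following holds on an open dense set.
\begin{itemize}
\item[(b)] On a further periodic orbit, the multipliers with exponents above
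a given bound are simple and have distinct moduli.
\item[(c)] Along a connection, $E_I\cap F_{I'}=0$, where $|I|=|I'|$.
\end{itemize}
The set is a subset of $\V$ in (b), and of the pairs consisting of a point of
$\V$ and a nearby connection of the same kind in (c).
\end{lemma}
\pf
A nontrivial real linear relation among the differentials in (a) would be a
vanishing sum of periodic forms.

Suppose a multiplier is multiple on an open subset of $\V$. On a smaller open
set its Jordan structure is constant, and it has a smooth eigenvector $w$.
Since it is multiple, there is an adjoint eigenvector $\psi\ne0$ with
$\la\psi,w\ra=0$. Differentiating $\mathcal Mw=\Lambda w$ gives
$\la\psi,\delta\mathcal M\,w\ra=0$ along $\V$. This periodic form is then a
combination of the differentials of the equations of $\V$, contrary to
Proposition \ref{rich}. Simple multipliers can be separated by (a), which
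proves (b).

If (c) fails on an open set, pass to the open subset where the intersection
has least dimension. There we have a connection form which vanishes along
$\V$, and the same contradiction.
\done

\section{Construction of a rapidly decaying tangent vector}
Throughout this section the hypotheses of Theorem \ref{abs} hold, $p$ is
rough, and $N\ge M$.

\subsection{Periodic orbits with two equal exponents}
\begin{lemma}\label{cross}
After an arbitrarily small perturbation, there are admissible orbits
$R_n^\pm$, $M\le n\le N+1$, whose periods differ from each other and from
those of the $\Gamma_i$, with the following properties.
\begin{itemize}
\item[(i)] $\pm\chi_\star(R_n^\pm)>0$, and the other exponents with
$k\in3\N$ are less than $\min(0,\chi_\star)$.
\item[(ii)] There are a set $I_n$ of $n-1$ modes of $\W$, and two further
modes $a_n,b_n$ of $\W$ in different sectors, such that
$\chi_{a_n}=\chi_{b_n}$ at each of $R_n^\pm$. The modes of $I_n$ have larger
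exponents and the remaining modes of $\W$ have smaller ones.
\item[(iii)] $\chi_{a_n}(R_n^-)$ exceeds by at most one the $n$th largest of
the numbers $\max_{1\le i\le3}\chi_a(\Gamma_i)$, where $a$ runs over the
modes of $\W$.
\end{itemize}
\end{lemma}
\pf
We treat one $n$ at a time, and stay on the manifold $\V$ where the
equalities already obtained persist. Take $\theta,\theta'$ from
Condition \ref{cC}. The absence of a common leading set of $n$ modes is an
open property of $(p,\theta,\theta')$. Call a mode relevant if its exponents
at $\Gamma_1,\Gamma_2,\Gamma_3$ all exceed $-B$. For large $B$, the other
modes have exponents far below zero and below the $(n+1)$st largest one,
throughout a neighborhood of the segment $[\theta,\theta']$.

Fix symmetric connections $\Gamma_1\to\Gamma_2\to\Gamma_3\to\Gamma_1$. By
Lemma \ref{gen}, we may assume that the multipliers of each $\Gamma_i$ with
exponents above $-B$ are simple, with distinct moduli. For each relevant
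$(k,j)$ we may also assume that (c) holds along the three connections for the
first $j$ modes of $\h_k$.

Consider admissible orbits which shadow this cycle, with periods tending to
infinity, and which spend fractions of time tending to $\vartheta_i$ near
$\Gamma_i$. The $j$th exterior power of the monodromy in $\h_k$ has a simple
dominant eigenvalue at each $\Gamma_i$. By (c), the transition coefficients
between the dominant directions are nonzero. So the sum of the first $j$
exponents tends to $\sum_{j'\le j}\chi_{(k,j')}(\vartheta)$, locally
uniformly in $p$. For any $j$, relevant or not, submultiplicativity gives the
corresponding upper bound. Thus each relevant exponent tends to
$\chi_a(\vartheta)$, and the others stay far below the $(n+1)$st.

By Lemma \ref{gen}(a), the relevant $\chi_a(\Gamma_i)$ can be varied
independently on $\V$. We may thus assume that on $\Sigma$ no two of the
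affine functions $\chi_a$ coincide and no three meet at a point. The leading
set of $n$ modes changes between $\theta$ and $\theta'$. So at some
$\theta^*\in\Sigma$, exactly two modes $a_n,b_n$ share the positions $n$ and
$n+1$. Their sectors differ, because the order within a sector is strict.

The line $\chi_{a_n}=\chi_{b_n}$ crosses $\Sigma$ at $\theta^*$. Choose
$\theta^\pm$ on it, close to $\theta^*$, with $\pm\chi_\star(\theta^\pm)>0$.
There is a small two-dimensional disc in $\V$ on which the two functions
$(\chi_{a_n}-\chi_{b_n})(\theta^\pm)$ are coordinates. Let $R_n^\pm$ be long
orbits as above with $\vartheta=\theta^\pm$. By uniform convergence and
Brouwer's theorem, both equalities in (ii) hold at some point of the disc.
The inequalities follow from the convergence and Condition \ref{cB}.
\done

\subsection{Orbits which break the symmetry}
Choose Poincar\'e sections along a symmetric solution, defined by conditions
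on $\pi_0u$. Let $\xi$ be the deviation of $\pi_0u$ from that solution and
let $\eta=u-\pi_0u$. The maps between sections in $\B$ are smooth and have
the form
\begin{equation}\label{maps}
\begin{aligned}
\xi_{j+1}&=A_j\xi_j+O(\|\xi_j\|^2+\|\eta_j\|^2),\\
\eta_{j+1}&=B_j\eta_j+O\big((\|\xi_j\|+\|\eta_j\|)\|\eta_j\|\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{shad}
Suppose $(A_j)$ has an exponential dichotomy on $\Z$. Let
$(\xi^0_j,\eta^0_j)$ satisfy (\ref{maps}) with errors $(e_j,e_j')$, and let
$h_j=\|\eta_j^0\|>0$ satisfy
\[
h_j\le Ch_{j+1},\qquad \|B_{j-1}\cdots B_i\|\le Ch_j/h_i\quad(i<j).
\]
If $\delta=\sum(\|\xi^0_j\|+h_j)$ and $e=\sum(\|e_j\|+\|e_j'\|/h_j)$ are
small enough, there is a true orbit, depending continuously on the data, with
\[
\sum_j\|\xi_j-\xi_j^0\|+\sup_j\|\eta_j-\eta_j^0\|/h_j\le C'e .
\]
\end{lemma}
\pf
The unknowns are $\xi-\xi^0\in\ell^1$ and
$\zeta=(\eta-\eta^0)/h\in\ell^\infty$. We invert the first equation by the
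dichotomy, and the second by summing from $-\infty$. On a ball of radius
$C'e$, the first component of the resulting map has Lipschitz constant
$O(\delta+e)$. The second has Lipschitz constant $O(1)$ in $\xi$ and
$O(\delta+e)$ in $\zeta$. So the map is a contraction in the norm
$K\|\xi-\xi^0\|_1+\|\zeta\|_\infty$, with $K$ large and fixed.
\done

Fix symmetric connections along the chain
\[
\Gamma_0\to R_M^-\to R_M^+\to R_{M+1}^-\to\cdots\to R_N^+\to R_{N+1}^- ,
\]
and call $\sigma_n$ the one from $R_n^-$ to $R_n^+$. We perturb again,
keeping the equalities of Lemma \ref{cross}. By Lemma \ref{gen} we may assume
that $\Gamma_0$ has a gap after its first $M$ modes in $\W$, and that (c)
holds for $\{\star\}$ on every link of the chain. We may also assume that (c)
holds on $\sigma_n$, in each sector, for $I_n$ and for
$I_n\cup\{a_n,b_n\}$.

Then for $a=\star,a_n,b_n$ there is a solution along $\sigma_n$ which is
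asymptotic to the Floquet solution $a$ at $R_n^-$, and to a multiple
$\kappa_a\ne0$ of the Floquet solution $a$ at $R_n^+$. For a passage with
$m^\pm$ turns around $R_n^\pm$, we put
\[
\Pi_a=\kappa_a\,\Lambda_a(R_n^-)^{m^-}\Lambda_a(R_n^+)^{m^+}.
\]

We replace the other links by nearby asymmetric connections
$\gamma_{M-1},\dots,\gamma_N$, where $\gamma_n$ ends at $R_{n+1}^-$. Apply
Lemma \ref{shad} with $\xi^0=0$ and with $\eta^0$ a small multiple of the
dominant solution in the sectors $\pm3$. It shows that the part $\eta$ of
$\gamma_n$ is asymptotic at \emph{both} ends to nonzero multiples of the
Floquet solution $\star$. Fix a reference section on each $\gamma_n$. Let
$A_n^-$ be the coefficient of $\gamma_{n-1}$ at $R_n^-$, and $A_n^+$ that of
$\gamma_n$ at $R_n^+$.

At the reference section of $\gamma_{n-1}$, let $F_n=F_{I_n}$, which has
codimension $n-1$. Let $d^-=(d_a^-,d_b^-):F_n\to\C^2$ give the asymptotic
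coefficients of the modes $a_n,b_n$ at $+\infty$. At the reference section of
$\gamma_n$, let $E_n=E_{I_n\cup\{a_n,b_n\}}$, which has dimension $n+1$. Let
$d^+:E_n\to\C^2$ give the coefficients at $-\infty$; its kernel is
$E_{I_n}$. For $\gamma_{M-1}$, let $E_{M-1}$ be the space belonging to the
first $M$ modes of $\Gamma_0$.

The kernel of each component of $d^\pm$ is a space $E_I$ or $F_I$, with $I$
equal to $I_n\cup\{a_n\}$ or $I_n\cup\{b_n\}$. By Lemma \ref{gen}(c) we may
therefore assume that
\begin{equation}\label{lines}
\begin{array}{l}
E_n\cap F_{n+1}=\C w_n\ne0\ \mbox{ for }M-1\le n\le N,\mbox{ and no component}\\
\mbox{of }d^-(w_{n-1})\mbox{ or of }d^+(w_n)\mbox{ vanishes for }M\le n\le N.
\end{array}
\end{equation}

\subsection{Gluing}
\begin{prop}\label{deep}
After a further arbitrarily small perturbation, there are an orbit in $\B$
from $\Gamma_0$ to $R_{N+1}^-$ and a nonzero solution $w\in\W$ of the
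linearized equation along it with the following behavior. It decays
exponentially as $t\to-\infty$, and its exponent as $t\to+\infty$ is at most
$\chi_{a_{N+1}}(R_{N+1}^-)$.
\end{prop}
\pf
For $M\le n\le N$ put
\[
z_n^*=\frac{d_a^-(w_{n-1})\,d_b^+(w_n)}{d_b^-(w_{n-1})\,d_a^+(w_n)}\ne0 ,
\]
and let $z=(z_n)$ range over a small closed polydisc about $z^*$. By
Lemma \ref{cross}(i), we can let $m^\pm\to\infty$ in each passage so that
$|\Pi_\star|$ stays bounded above and below. We keep all these integers
comparable to one large number $m$.

By Lemma \ref{gen}(a), there is a perturbation of size $O(1/m)$, continuous
in $z$, which fixes the multipliers of $\star,a_n,b_n$ at each $R_n^-$ and
adjusts those at $R_n^+$ so that
\begin{equation}\label{tune}
\Pi_\star\to A_n^+/A_n^-,\qquad \Pi_{b_n}/\Pi_{a_n}\to z_n .
\end{equation}
Here and below, limits are taken as $m\to\infty$ and are uniform in $z$.

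\emph{The orbit.} Concatenate the continuations of
$\gamma_{M-1},\sigma_M,\gamma_M,\dots,\gamma_N$, switching halfway through
each stay. Along $\sigma_n$, take for $\eta^0$ the multiple of the solution
$\star$ which matches the incoming coefficient. By (\ref{tune}) it matches
the outgoing one with relative error $o(1)$. Now apply Lemma \ref{shad} about
the symmetric orbit which shadows the chain. The number $\delta$ is small,
independently of $m$, if the $\gamma_n$ were taken close enough to $\h_0$,
and $e\to0$. We obtain a true orbit, continuous in $z$, whose $\ell^1$
distance from the concatenation tends to zero.

\emph{One passage.} Let $\Phi_n$ be the solution operator on $\W$ along this
orbit, between the reference sections of $\gamma_{n-1}$ and $\gamma_n$. Let
$Y^m$ be subspaces converging to a closed complement $Y$ of $E_{I_n}$. We
claim that $\Phi_n^{-1}Y^m\to F_n$. We also claim that if
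$w^m\in\Phi_n^{-1}Y^m$ and $w^m\to w$, then
\begin{equation}\label{pass}
\Phi_nw^m/\Pi_{a_n}\to w^+\in E_n\cap Y,\qquad
d^+(w^+)=\big(d_a^-(w),\,z_nd_b^-(w)\big).
\end{equation}

Indeed, normalize solutions by the growth of the solution $a_n$ along
$\sigma_n$. The equation along $\sigma_n$ then splits, uniformly, into an
exponentially growing part of dimension $n-1$, the two lines $a_n,b_n$, and
an exponentially decaying part. The solutions on the two lines are bounded
above and below during the passage, since their exponents differ by
$O(1/m)$. If we remove $j_0$ turns at each end, the true equation differs
from this one by $O(e^{-\epsilon j_0})+o(1)$ in $\ell^1$.

By roughness of dichotomies and Gronwall's inequality, the true equation has
a growing part of dimension $n-1$ and a complementary part which is uniformly
bounded forward in time. At the exit the former tends to $E_{I_n}$, and at
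the entrance the latter tends to $F_n$. Since $Y^m$ is uniformly transversal
to $E_{I_n}$, the first claim follows, and the normalized solution starting
at $w^m$ is uniformly bounded. By smoothing it has limit points at the exit.
They are bounded backward along $\gamma_n$, so they lie in $E_n\cap Y$.
Finally, pair the solution with the adjoint solutions $a_n$ and $b_n$ along
$\sigma_n$. These pairings change by $O(e^{-\epsilon j_0})+o(1)$ over the
shortened passage. Letting $j_0\to\infty$ gives the value of $d^+(w^+)$,
which determines $w^+$. This proves (\ref{pass}).

\emph{A broken solution.} Choose $\beta_n\in E_n$ with $d^+(\beta_n)=(0,1)$.
At the last reference section, let $Z_N$ be the space of vectors with the
required forward decay. Then $Z_N\to F_{N+1}$. For $n=N,\dots,M$ define
\[
Z_{n-1}=\Phi_n^{-1}(Z_n\oplus\C\beta_n).
\]
By (\ref{lines}), $F_{n+1}\oplus\C\beta_n$ is a complement of $E_{I_n}$.
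Hence $Z_{n-1}\to F_n$, by induction. At the first reference section,
$Z_{M-1}$ meets the space $E_{M-1}$ of the true orbit in a line. This line is
spanned by a vector $w^m_{M-1}\to w_{M-1}$, continuous in $z$.

Now define $w_n^m\in Z_n$ and the jumps $\iota_n\in\C$ successively by
\[
\frac{d_a^+(w_n)}{d_a^-(w_{n-1})\,\Pi_{a_n}}\;\Phi_nw^m_{n-1}
=w_n^m+\iota_n\beta_n .
\]
By (\ref{pass}), $w_n^m\to w_n$ and
\[
\iota_n\to d_b^+(w_n)\,(z_n/z_n^*-1).
\]
The jumps are continuous in $z$. By Brouwer's theorem, for large $m$ they all
vanish at some point of the polydisc. There the pieces form a single
solution, which has the required behavior at both ends.
\done

\paragraph{Proof of Theorem \ref{abs}.}
Given $B>0$, let $\mathcal O_B$ be the $C^2$ interior of the set of
$p\in\mathcal U$ for which the infimum in (\ref{goal}) is less than $e^{-B}$.
Approximate a smooth parameter in $C^{r-1}$ by a rough one, and apply
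Proposition \ref{deep}. By Lemma \ref{cross}(iii), we may take $N$ so large
that the forward exponent of $w$ is less than $-B$. Then
$\|\re w(t+1)\|<e^{-B}\|\re w(t)\|$ at some time $t$.

The orbit and $\re w$ converge exponentially as $t\to-\infty$. So the orbit
lies on the strong unstable manifold of $\Gamma_0$ belonging to all its
positive exponents, and $\re w$ is tangent to that manifold. The manifold
lies in $\A$. Two nearby points of it therefore give a quotient less than
$e^{-B}$ in (\ref{goal}). Compact parts of the manifold continue to nearby
parameters, so the perturbed parameter belongs to $\mathcal O_B$.

We may now smooth this parameter within $\mathcal O_B$, by a change which is
small in $C^{r-1}$. As $r$ was arbitrary, $\mathcal O_B$ is open and dense
among the smooth parameters in $\mathcal U$. Its intersection over $B\in\N$
is the required residual set.
\done

\section{A torus which satisfies the conditions}
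The torus has three parts. A long thin tube makes the flux chaotic. A wide
band of constant curvature produces the crossings. A small bump, with a force
just upstream of it, produces the instabilities. In the limit that we shall
take, the last two parts feel the flux but do not affect it.

\subsection{The flux}
The tube will realize the system
\begin{equation}\label{ode}
Dc=F+\re(\beta_1z_1+\beta_5z_5)+\mathcal R[c],\qquad
Dz_l=1-ilcz_l\quad(l=1,5).
\end{equation}
Here $\mathcal R[c](t)$ is a smooth time-invariant functional of the past of
$c$, defined for $\frac12\le c\le\frac32$. We call it \emph{small} if it is
uniformly small and its derivative is small in the norms
$\sup_{t\le0}e^{\epsilon t}|\cdot|$, $0\le\epsilon\le\frac18$. The next lemma
is proved in the appendix.

\begin{lemma}\label{drive}
There are $F\in\R$ and $\beta_1,\beta_5\in\C$ for which (\ref{ode}) with
$\mathcal R=0$ has four hyperbolic periodic orbits with distinct periods,
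pairwise joined by transversal connections. Their fluxes $c_0,\dots,c_3$ take
values in $(\frac34,\frac54)$. The distributions $\mu_i$ of these values are
linearly independent, and $\int c^2d\mu_1<\int c^2d\mu_2$.

For small $\mathcal R$, the orbits and connections persist on a
three-dimensional manifold of solutions. Along them, every solution of the
variational equation which is $O(e^{|t|/16})$ as $t\to-\infty$ is tangent to
that manifold.
\end{lemma}

\subsection{Estimates on the exponents}
We now consider (\ref{sector}) with prescribed time-periodic $c$, $U$ and
$\Omega$, on a circle or on the line. We allow $\rho\ge0$ to have compact
support. The equation is then understood in variational form, with
$\omega\in L^2_tH^1_y$ and state $\sqrt\rho\,\omega$. A bar denotes the time
average.

\begin{lemma}\label{band}
Fix $\ell,\eta,C_0>0$. There are $\epsilon_0$ and $r_0$, and for each $B$ a
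number $K(B)$, with the following property. Suppose that
$\rho=\sech^2(y/\ell)$ for $|y|\le3\ell$ and $\rho\le1/50$ elsewhere. Suppose
that $|c|+|\dot c|\le C_0$ and $|\Omega|\le B$, and that $U,U_t,\Omega$ have
$C^{r_0}$ norms at most $\epsilon_0$ on $|y|\le3\ell$. Then
\begin{equation}\label{asym}
\Big|\chi_{(k,j)}+1+k^2\tau^2-\frac1{4\ell^2}
+\frac{\overline{c^2}}4\,\tau\Big|\le\frac\eta2,\qquad
\tau=1+\frac{j-1/2}{\ell|k|},
\end{equation}
whenever $|k|\ge K(B)$ and $\tau\le2$.
\end{lemma}
\pf
Let $k>0$ and work in $L^2(\rho\,dy)$. The P\"oschl--Teller problem
$-e''+k^2e=\lambda\sech^2(y/\ell)\,e$ has eigenvalues
$\lambda_j=k^2\tau^2-1/(4\ell^2)$, with gaps at least $2k/\ell$. For its
normalized eigenfunctions,
$\int|e_j|^2dy=\partial\lambda_j/\partial(k^2)=\tau$.

Let $n$ be the number of $j$ with $\tau\le2$. By Agmon's estimate,
$e_1,\dots,e_n$ are exponentially small in $k$ for $|y|\ge3\ell/2$. We cut
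them off inside $|y|\le2\ell$ and orthonormalize them, with exponentially
small errors. The same estimate applied to the actual $\rho$ shows that
$Q(\varphi)\ge(\lambda_{n+1}-1)\|\varphi\|^2$ on their orthogonal
complement.

We first substitute $\omega=e^{c\phi/2}\varphi$, where $\phi=y$ for
$|y|\le5\ell/2$ and $\phi=0$ for $|y|\ge3\ell$. The drift becomes a skew
operator supported in $|y|\ge5\ell/2$, plus a bounded potential. On
$|y|\le5\ell/2$ this potential is $-c^2/(4\rho)-\dot cy/2$.

Next we average the term $ikU/\rho$, in the manner of \cite{We}. With
semiclassical parameter $1/k$, the operator
$H=k^{-2}\rho^{-1}(k^2-\partial_y^2)$ has symbol $H_0=(1+\xi^2)/\rho$. The
Hamiltonian flow of $\sqrt{H_0}$ has a constant period on $\{H_0\le10\}$,
which lies in $|y|<2\ell$. Averaging over this flow, we write
$U/\rho=G(H_0)+\{H_0,g\}$ on $\{H_0\le9\}$. Here $G$ and $g$ are real, smooth
and $O(\epsilon_0)$, and $g$ is supported in $\{H_0\le10\}$. Let $\hat g$ be
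a self-adjoint quantization supported in $|y|\le2\ell$. The symbol calculus
gives
\[
e^{-\hat g}(\partial_t+k^2H+ikU/\rho)e^{\hat g}
=\partial_t+k^2H+ikT+O(\epsilon_0),
\]
where $T$ is self-adjoint and $Te_j=G(\lambda_j/k^2)e_j+O(1/k)$.

Write the new unknown as $\varphi=\sum_{j\le n}\varphi_je_j+\varphi^\perp$.
Using (\ref{nonloc}), we obtain
\begin{gather*}
\dot\varphi_j=-d_j(t)\varphi_j+O(\|\varphi-\varphi_je_j\|),\qquad
\overline{\re d_j}=1+\lambda_j+\tfrac14\overline{c^2}\,\tau
+O(\epsilon_0)+o(1),\\
\tfrac12\tfrac d{dt}\|\varphi^\perp\|^2\le-\lambda_{n+1}\|\varphi^\perp\|^2
+C\|\varphi\|\,\|\varphi^\perp\|+Ck^{-2}\|\varphi\|^2 .
\end{gather*}
The error terms in the first equations are the components of a bounded
operator, and $\re d_j=\lambda_j+O(1)$. The term with $\dot c$ has average
zero. The constant in $O(\epsilon_0)$ does not depend on $B$, since $d_j$
involves $\Omega$ only on $|y|\le2\ell$.

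The gaps are of order $k$. So for each $j\le n$, the cones which compare the
first $j$ components with the rest are strictly invariant for all apertures
between $C'/k$ and $k/C'$. Hence the $j$th Floquet solution stays within an
angle $O(1/k)$ of $e_j$, and its exponent is $-\overline{\re d_j}+O(1/k)$.
\done

Put $\Delta=\frac18\big(\int c^2d\mu_2-\int c^2d\mu_1\big)$ and
$\eta=\Delta/100$. Choose $\ell$ large, with $3\ell$ congruent to the golden
ratio modulo one.

\begin{lemma}\label{mis}
For each $K_0$ there is $B_0$ with the following property. Suppose that at
$\Gamma_1,\Gamma_2,\Gamma_3$ the fluxes are close to $c_1,c_2,c_3$, and that
(\ref{asym}) holds with error $\eta$ for $|k|\ge K_0$. Let $\theta$ and
$\theta'$ be close to $(1,0,0)$ and $(0,1,0)$. If a set $I$ is leading for
both, then $\chi_a(\theta)>-B_0$ for all $a\in I$. The closeness required
depends only on $\Delta$.
\end{lemma}
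\pf
Let $\tau_0$ be $1.2$ or $1.8$, and let $E$ be large. At least
$\eta\sqrt E/12$ consecutive $k\in1+3\N$ satisfy
$\sqrt E/k\in[\tau_0,\tau_0+\eta]$. Any $n$ consecutive multiples of the
golden ratio are $C/n$-dense modulo one. So for these $k$, the numbers
$k\tau=k+(j-\frac12)/\ell$ near $\sqrt E$ have gaps at most
$C/(\ell\eta\sqrt E)$. Their squares have gaps less than $\eta$, as $\ell$ is
large. Hence, for every large $E$, there is a mode with $k\ge K_0$,
$|\tau-\tau_0|\le2\eta$, and $|\chi(\theta)+E|\le4\eta$.

Let $-B=\min_I\chi(\theta)$ and suppose $B$ is large. Choose $a$ as above
with $\tau_0=1.8$ and $E=B-5\eta$, and $b$ with $\tau_0=1.2$ and $E=B+5\eta$.
Then $a\in I$ and $b\notin I$. From $\theta$ to $\theta'$, the weighted
average of $c^2/4$ increases by at least $\Delta$. Thus
\[
\chi_b(\theta')-\chi_a(\theta')\ge-18\eta+(0.6-4\eta)\Delta-4\eta>0 ,
\]
and $I$ is not leading for $\theta'$.
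\done

Let $\rho_B\ge0$ be smooth and compactly supported, equal to
$\sech^2(y/\ell)$ on $|y|\le3\ell$ and at most $1/100$ elsewhere. Fix $C_0$
larger than all $|c_i|+|\dot c_i|$, and fix $0<\upsilon<\min(1,\epsilon_0)$.
By the \emph{isolated band} we mean (\ref{sector}) on the line with
$\rho=\rho_B$, $U=\upsilon$, $\Omega=0$ and $c=c_i$. All its exponents are at
most $-1$. Take $B_0$ from Lemma \ref{mis} with $K_0=K(1)$. Choose $M\ge2$
larger than the number of modes of $\W$ whose exponent in the isolated band
is at least $-B_0-1$ for some $i$.

\subsection{The instabilities}
Let $\varrho\ge0$ be smooth and compactly supported, with $\int\varrho=1$ and
$\varrho\le1/100$. For real $g\in C_c^\infty(-2,-1)$ put
\[
\Omega_c(y)=-\int_y^\infty e^{c(y-y')}g(y')\,dy',\qquad\mbox{so that}\quad
\Omega_c'=c\Omega_c+g .
\]
By the \emph{isolated bump} we mean (\ref{sector}) on the line with
$\rho=\varrho(y/h)$, $U=\upsilon$, $\Omega=\Omega_c/h$ and $c=c_i$.

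\begin{lemma}\label{bump}
Given $\kappa>0$, we can choose $g$ and then a small $h$ so that the
exponents of the isolated bump have the following properties.
\begin{itemize}
\item[(i)] $h\chi_\star>\frac12$ for $i=0,3$, and $-2\kappa<h\chi_\star<0$
for $i=1,2$. All other modes with $k\in3\N$ have negative exponents.
\item[(ii)] For $i=0$, at least $M$ modes of $\W$ have positive exponents.
For $i\ne0$, every mode $(k,j)$ of $\W$ has exponent less than both $-B_0-1$
and $-10k^2$.
\end{itemize}
\end{lemma}
\pf
Fix $k>0$ and use the time $t/h$. As $h\to0$, the weight $\rho/h$ tends to
the Dirac mass at $0$, and $c$ is frozen on bounded time intervals. The limit
equation is
\[
-\omega''+c\omega'+(k^2+ik\upsilon)\omega
=-\dot\omega(0)\,\delta_0+\tfrac i2\,\omega(0)\,e^{-k|y|}\Omega_c' .
\]
Put $q=(k^2+ik\upsilon+c^2/4)^{1/2}$ and $\zeta=\zeta_k(c)=k+q-c/2$. The
Green's function from $y\le0$ to $0$ is $e^{(q-c/2)y}/(2q)$. Therefore
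$\dot\omega(0)=\lambda_k(c)\,\omega(0)$, where
\[
\lambda_k(c)=-2q+\frac{i\zeta}{2(\zeta+c)}\int e^{\zeta y}g(y)\,dy .
\]
The energy estimate bounds $\omega$ in $L^2_tH^1_y$, so $\omega$ is
asymptotically constant across the bump. By compactness, the solution
operator over a time $t\in[1,2]$ converges in norm, uniformly in $c$, to
$e^{t\lambda_k(c)}$ times the projection onto the constants. Composing these
operators over a period gives
\[
h\chi_{(k,1)}\to\int\re\lambda_k\,d\mu_i,\qquad h\chi_{(k,2)}\to-\infty .
\]

We claim that the contributions of $g$ to these integrals, regarded as
sequences in $k$, are dense in the space of null sequences with values in
$\R^4$. Otherwise, by the Hahn--Banach theorem, there are real measures
$\nu_k$ in the span of the $\mu_i$, summable and not all zero, with
\[
\sum_k\operatorname{Im}\int\frac{\zeta_k}{\zeta_k+c}\,e^{\zeta_ky}\,
d\nu_k(c)=0
\]
for $-2<y<-1$. By analyticity this holds for all $y<0$. Each $\zeta_k$ is
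injective, since $\re\zeta_k'<0$. Its image lies in the upper half-plane,
with $2k-1<\re\zeta_k<2k+1$. So these arcs and their conjugates are pairwise
disjoint. The left side is the Laplace transform of a finite measure on the
arcs. Integrating against exponentials in $y$, we see that the Cauchy
transform of this measure vanishes on a half-plane, and so on the connected
complement of the arcs. The arcs have zero area, so the measure is zero. Thus
every $\nu_k$ vanishes, a contradiction.

We can therefore choose $g$ so that $(\int\re\lambda_k\,d\mu_i)_{i=0}^3$ is
close to $(1,-\kappa,-\kappa,1)$ for $k=3$, close to $(1,-1,-1,-1)$ for $M$
values of $k$ prime to $3$, and has entries less than $-1$ for all other $k$.

It remains to treat large $k$ uniformly in $h$. Since
$|v|\le\frac h2\|\omega\|_\infty$, we have
$|\int v\Omega'\bar\omega|\le C_g\|\omega\|_\infty^2\le C_gQ(\omega)/k$.
Hence all exponents with $k\ge2C_g$ are less than $-50k^2$. This settles all
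but finitely many sectors, and for those we take $h$ small.
\done

\subsection{Verification of the conditions}
Fix a small $\kappa$, and take $g$ and $h$ from Lemma \ref{bump}. We may
assume that the bump is supported in $|y|<\frac14$. Let $\eps$ be small and
put $L=\eps^{-1/2}$. Let
\[
b(s)=b_0(s)\big(1+\tfrac12\cos s+\tfrac12\cos5s\big),
\]
where $b_0\ge0$ is smooth, has compact support, and satisfies
$\sum_nb_0(s+2\pi n)=1/(2\pi)$. The circle consists of the following arcs.
\begin{itemize}
\item The \emph{tube} $|s|\le L$, on which
\[
\frac1\rho=\frac1\eps+\frac{b(s)}{\eps^{5/2}},\qquad
f=1+\re\sum_{l=1,5}\frac{4\beta_l}{il}\,e^{ils}.
\]
\item The \emph{core} $-3\le y\le2L$, on which $f=\upsilon+g/h$ and
$\rho=\eps+\varrho(y/h)+\rho_B(y-L)$. The term $\eps$ is smoothly cut off
near $|y-L|\le3\ell$, inside the set where $\rho_B(y-L)>0$.
\item Two \emph{buffers} of $s$-length $L$, one on each side of the core, on
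which $\rho=\eps$ and $f=\upsilon$.
\item Two arcs of $s$-length one joining the buffers to the tube, on which
$\rho=\eps$ and $f$ is interpolated.
\end{itemize}

\begin{prop}\label{ex}
For small $\eps$, and an interval $J$ in a buffer, this parameter satisfies
the hypotheses of Theorem \ref{abs}.
\end{prop}
\pf
Constants may depend on all choices made before $\eps$.

\emph{The flux.} Since $|b'|\le C\sqrt b$, we have $\rho\le\eps$ and
$|\rho_s|\le C\eps^{1/4}$ outside the core. Prescribe
$c(t)\in[\frac12,\frac32]$, and let $U$ be the bounded solution of the first
equation in (\ref{sym}). Its vorticity, and its variation under a change
$\delta c$ with $|\delta c|\le1$, satisfy
\[
D\Omega+c\Omega_s-(\rho\Omega_s)_s=-f_s,\qquad
D\,\delta U+c\,\delta U_s-\rho\,\delta U_{ss}=\Omega\,\delta c .
\]
The maximum principle gives $|U|\le C$ and $|\Omega|+|\delta U|\le C/\eps$.

Let $d$ be the $s$-distance to a given arc. Wherever $d=0$, or $\rho$ and
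$\rho_s$ are small, both operators above send $\cosh(d/2)$ to at least
$\frac15\cosh(d/2)$. We use this barrier on the tube, with an arc containing
the support of $b$, to compare $U$ with the inviscid solution
\[
U^0=1+\re\sum_{l=1,5}\frac{4\beta_l}{il}\,z_l(t)\,e^{ils},\qquad
Dz_l=1-ilcz_l .
\]
Applying it in turn to $U-U^0$, $U_s-U^0_s$ and $\delta U-\delta U^0$, we
bound each of them by $C\eps^{1/4}+C\eps^{-1}e^{-L/2}\cosh(d/2)$. As
$\frac18<\frac15$, the estimates for variations also hold with the time
weights used in Section 5.1.

The function $\eps^{5/2}/\rho-b$ is $O(\eps^{3/2})$ both uniformly and in
total variation. Moreover
\[
\int UU_s\,\varpi\,ds=-\tfrac12\int U^2\varpi_s\,ds,\qquad
\int U^0U_s^0\,b\,ds=\re(\beta_1z_1+\beta_5z_5).
\]
The second identity holds because the quadratic terms have frequencies
$2,4,6,10$. Hence (\ref{sym}) reduces to (\ref{ode}), with $\mathcal R$
arbitrarily small as $\eps\to0$. A solution of the linearization of
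(\ref{sym}) which is $O(e^{|t|/16})$ in the past is determined by its flux.
So Lemma \ref{drive} gives Condition \ref{cA}, with fluxes and periods
tending to those of the $c_i$.

\emph{The flow on the core.} Along $\Gamma_i$, let $\Omega^1$ be the solution
of $\partial_y\Omega^1=c\Omega^1+g/h$ which is periodic in $y$. On the core
and the buffers it is exponentially close to $\Omega_c/h$. In the equation
for $\Omega-\Omega^1$, the source due to $g$ is replaced by $-D\Omega^1$,
which is bounded. Thus $|\Omega|\le B_1$, with $B_1$ independent of $\eps$.

On the core and the buffers, the sources in the equations for $U-\upsilon$
and $\Omega-\Omega^1$ are bounded by $Ce^{y/2}1_{y\le-1}$, up to
exponentially small terms. For such sources $C\eps\min(e^{y/4},e^{-1/8})$ is
a supersolution. We add $Ce^{-L/2}\cosh(d/2)$, with $d$ the distance to the
core, to control the ends of the buffers. It follows that
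\[
|U-\upsilon|+|\Omega-\Omega_c/h|\le C\eps\quad\mbox{on the core}.
\]
Interior estimates give convergence of derivatives on the band. So
Lemma \ref{band} applies to each $\Gamma_i$ for $|k|\ge K(B_1+1)$.

\emph{The remaining sectors.} Fix $k\ne0$. We claim that the monodromy
operator, acting on $\sqrt\rho\,\omega$, is close in norm to the direct sum
of those of the isolated bump and the isolated band, extended by zero. Take
bounded data, converging weakly near the bump and near the band as
$\eps\to0$. By (\ref{nonloc}), the solutions are bounded in $L^2_tH^1_y$.
So the part of $\iint\rho|\omega|^2$ away from the bump and the band is
$O(\eps)$. Near each of them, $\rho\omega_t$ is bounded in $L^2_tH^{-1}_y$.
Thus $\sqrt\rho\,\omega$ converges strongly in $L^2_{t,y}$, and the limit
solves the isolated problem. The energy identity, started at a time of strong
convergence, gives strong convergence at the end of the period. This proves
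the claim. Hence the finite exponents converge, with multiplicity, to those
of the two isolated problems.

\emph{Conclusion.} Condition \ref{cB} follows from Lemma \ref{bump}(i),
because the exponents of the isolated band are negative. The same lemma gives
$h\chi_\star(\Gamma_3)>\frac12$ and $h\chi_\star(\Gamma_i)>-2\kappa$ for
$i=1,2$. So $\theta_3<4\kappa$ on $\Sigma$. For small $\kappa$, the segment
$\Sigma$ therefore contains points $\theta,\theta'$ as in Lemma \ref{mis}.

By Lemma \ref{bump}(ii), $\Gamma_0$ has at least $M$ positive exponents in
$\W$. At $\Gamma_1,\Gamma_2,\Gamma_3$, the exponents of the bump in $\W$ lie
below those in (\ref{asym}). So (\ref{asym}) holds there with error $\eta$,
for all sectors of $\W$ with $|k|\ge K_0$. Also, fewer than $M$ modes of $\W$
have exponent above $-B_0$ at one of these three orbits. By Lemma \ref{mis},
a set which is leading for both $\theta$ and $\theta'$ has fewer than $M$
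elements. This is Condition \ref{cC}.

We have used only hyperbolicity, transversality, the hypotheses of
Lemma \ref{band}, and strict inequalities in finitely many sectors. All of
these persist under $C^2$-small changes of $p$ supported in $\bar J$.
\done

\section{Inertial Manifolds}
\paragraph{Proof of Theorem \ref{main}.}
Proposition \ref{ex}, Theorem \ref{abs} and Baire's theorem give smooth data
satisfying (\ref{goal}) with $\nu=\alpha=1$. If $S(t)^{-1}$ is Lipschitz on
$\A$ for one $t>0$, then it is so for all $t>0$. So (\ref{goal}) survives the
rescaling to general $\nu$ and $\alpha$. The flow of a Lipschitz ODE has a
Lipschitz inverse, and hence there is no Lipschitz inertial form.

For the remaining assertion we recall the argument of \cite{Ro1} (see also
\cite{KZ}). Suppose that $\A$ lies in a Lipschitz submanifold. Near each
point of $\A$, differences $w$ of points of $\A$ satisfy $\|w\|\le C\|Tw\|$
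for some bounded operator $T$ of finite rank. Let $P_n$ be the projection
onto the Fourier modes of order at most $n$. Then $\|T(1-P_n)\|\to0$. By
compactness, there are $n$, $C$ and $\delta$ such that
$\|w\|\le C\|P_nw\|$ whenever $\|w\|\le\delta$.

For the difference of two solutions on $\A$, the equation gives
$\|P_n\dot w\|\le C_n\|w\|$. So $\|P_nw\|$ can decrease only at a bounded
exponential rate while $\|w\|\le\delta$. As $\A$ is bounded, we obtain
$\|w(1)\|\ge C^{-1}\|w(0)\|$ for all such differences, contrary to
(\ref{goal}).
\done

\section{Appendix}
We prove Lemma \ref{drive}. The reduction of a triple zero eigenvalue to the
Michelson equation follows \cite{IR}. We use two results.
\begin{itemize}
\item Wilczak \cite{Wi}: for some $a>0$, the equation
$Y'''+Y'+\frac12Y^2=a^2$ has an orbit homoclinic to the saddle-focus
$Y=\gamma:=a\sqrt2$.
\item Shilnikov \cite{Sh}: let a three-dimensional flow have a homoclinic
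loop to a saddle-focus whose complex eigenvalues are closer to the imaginary
axis than the real one. Then there is a sequence of hyperbolic periodic
orbits, each making one turn along the loop, which converge to the loop and
are pairwise joined by transversal connections.
\end{itemize}
In Wilczak's equation the eigenvalues have sum zero, so Shilnikov's condition
holds. With $\xi=Y-\gamma$, the equation is
\begin{equation}\label{mich}
\xi'''+\xi'+\gamma\xi+\tfrac12\xi^2=0 .
\end{equation}
The periods of Shilnikov's orbits tend to infinity, and we pass to a
subsequence along which they increase. The distributions of $\xi$ have no
atoms and tend weakly to the Dirac mass at $0$. So they span a space of
infinite dimension. By (\ref{mich}), the means $\bar\xi$ are negative, and
they tend to zero. We choose four of these orbits with independent
distributions, two of them with different means.

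Now take $\mathcal R=0$ in (\ref{ode}). The equilibria correspond to the
zeros of
\[
\Phi(c)=F-c+\re\sum_l\frac{\beta_l}{1+ilc},
\]
and we choose $F$ so that $\Phi(1)=0$. Put $r_l=il\beta_l/(1+il)$. The
characteristic polynomial at this equilibrium is
$H(\lambda)\prod_l((\lambda+1)^2+l^2)$, where
\[
H(\lambda)=\lambda+1+\frac12\sum_l\Big(\frac{r_l}{\lambda+1+il}
+\frac{\bar r_l}{\lambda+1-il}\Big).
\]
By partial fractions, this can be any real monic quintic whose
$\lambda^4$ coefficient is $5$. We make it
\[
(\lambda^3+\delta^2\lambda+\delta^3\gamma)(\lambda+2)(\lambda+3).
\]
At $\delta=0$ we have $H(0)=H'(0)=0$, and so
$\Phi''(1)=2\big(H(0)+H'(0)-2\big)=-4$. The kernel of the linearization is a
line on which $x=c-1$ does not vanish. Hence $x,\dot x,\ddot x$ are
coordinates on the center manifold, where
\[
\dddot x+\delta^2\dot x+\delta^3\gamma x=qx^2+\cdots .
\]
Here $q\ne0$, because the equilibrium at $\delta=0$ has multiplicity exactly
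two. The dots stand for terms which are cubic, or quadratic with a factor
$\delta$, $\dot x$ or $\ddot x$. In the variable $\xi=-2qx/\delta^3$ and the
time $\delta t$, this is (\ref{mich}) up to an error $O(\delta)$ in $C^1$ on
compact sets. For small $\delta$, the four orbits, their connections and the
independence of their distributions persist. Since
$\overline{c^2}=1-\delta^3\bar\xi/q+O(\delta^6)$, two of the orbits have
different values of $\overline{c^2}$. We number the orbits accordingly and
fix $\delta$.

The center manifold is obtained by cutting off the nonlinearity and solving
the Lyapunov--Perron equation on $t\le0$. That equation is a contraction in
the norm $\sup e^{t/16}|\cdot|$, and in the norms with nearby weights. It
remains one when a small $\mathcal R$ is added, after cutting off its
argument. So each center coordinate still determines a unique past
trajectory. These trajectories define a three-dimensional vector field which
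is $C^1$-close to the original one (see \cite{VG}). The periodic orbits and
the connections therefore persist. Uniqueness for the linearized
Lyapunov--Perron equation gives the last assertion of the lemma.
\quad$\blacksquare$

\end{document}
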